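\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Peq}{\mathbb P_{\rm eq}}
\newcommand{\Eeq}{\mathbb E_{\rm eq}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Local equilibrium beyond shocks]{Local equilibrium and the second law beyond shocks for driven lattice gases with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a superexponential two-block estimate on the Euler time scale for one-dimensional driven lattice gases with a Gibbs invariant measure. It remains valid after shocks form. It requires no attractiveness, no artificial viscosity, and no convexity of the flux. As a consequence, the density is strongly compact, and each of its limits is a weak solution of the conservation law that satisfies the thermodynamic entropy inequality. The main tool is an estimate showing that, at every scale, the height function is almost affine on all but a few space-time squares.
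\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

We consider exclusion processes with speed change on the discrete circle $\T_N=\Z/N\Z$. These are the Markov chains $\eta_t\in\{0,1\}^{\T_N}$ generated by
\begin{equation}\label{e.L}
	LF(\eta)=\sum_{x\in\T_N}c_x(\eta)\big(F(\eta^{x,x+1})-F(\eta)\big).
\end{equation}
Here $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. A function $g$ is {\em local} if it depends on finitely many sites, and $g_x(\eta)=g(\eta(x+\cdot))$ is its translate. The rate $c\geq0$ is local, does not depend on $N$, and vanishes when $\eta(0)=\eta(1)$. We assume the following.
\begin{itemize}
	\item[(A1)] If $\eta(0)\neq\eta(1)$, then $c(\eta)+c(\eta^{0,1})>0$.
	\item[(A2)] For some local function $U$ and all large $N$, the probability measure $\nu_N\propto e^{-H_N}$ is invariant, where $H_N=\sum_{x\in\T_N}U_x$.
\end{itemize}
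With $|\eta|$ the number of particles, the pressure and the free energy are
\[
	p(\lambda)=\lim_{N\to\infty}\frac1N\log\sum_\eta e^{\lambda|\eta|-H_N(\eta)}
	\quad\text{and}\quad
	s(\rho)=\sup_{\lambda\in\R}\big(\lambda\rho-p(\lambda)\big).
\]
Let $\nu^\rho$ be the Gibbs measure on $\{0,1\}^\Z$ with interaction $U$ and density $\rho\in[0,1]$, and write $\hat g(\rho)=\int g\,d\nu^\rho$. The instantaneous current is $J(\eta)=c(\eta)(\eta(0)-\eta(1))$, and the {\em flux} is $j=\hat J$. The last assumption is that the gas is driven:
\begin{itemize}
	\item[(A3)] The flux $j$ is not identically zero.
\end{itemize}

The standard example is the model of Katz, Lebowitz, and Spohn~\cite{KLS},
\begin{equation}\label{e.KLS}
	c(\eta)=\eta(0)(1-\eta(1))\big[1+a(1-\eta(-1)-\eta(2))+b(\eta(-1)-\eta(2))\big],
\end{equation}
with $|a|,|b|<1$. It preserves an Ising measure. Already for $b=0$, its flux $\rho(1-\rho)(1+a(1-2\rho))$ has an inflection point as soon as $|a|>1/3$.

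\subsection{Informal discussion of the results}

When space and time are both scaled by $N$, the density is expected to solve
\begin{equation}\label{e.cl}
	\partial_t\rho+\partial_xj(\rho)=0.
\end{equation}
To derive~\eqref{e.cl}, one must replace the average current in a small macroscopic block by the flux of the average density there. For a block of large but fixed size, this is the classical one-block estimate. The difficulty is to exclude oscillations of the density on the scales between $1$ and $N$, which is the content of the two-block estimate. Its usual proof relies on diffusion, and in time $N$ diffusion reaches only the scale $\sqrt N$. For this reason, it has been an open problem whether a general lattice gas obeys~\eqref{e.cl}, even weakly, once shocks have formed.

We show that it does. We also show that it obeys the second law of thermodynamics in the local form
\begin{equation}\label{e.second}
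	\partial_ts(\rho)+\partial_xq(\rho)\leq0,
	\qquad\text{where}\quad q(\rho)=\int_0^\rho s'(u)j'(u)\,du.
\end{equation}

One might hope for~\eqref{e.second} with every convex function in place of $s$, so that $\rho$ would be the Kru\v zkov solution~\cite{Kruzhkov}. In this generality, that is false. For $a_0>0$, take
\[
	c(\eta)=a_0\1_{\{\eta(0)\neq\eta(1)\}}+\big[(\eta(0)-\eta(1))(1-\eta(-1)-\eta(2))\big]^+.
\]
The translates of $c(\eta)-c(\eta^{0,1})$ sum to zero, so (A2) holds with $U=0$, and $j(\rho)=\rho(1-\rho)(1-2\rho)$. Start with the half circle to the left of the origin full and the other half empty. The leading hole has two particles on its left, so it advances at rate $a_0$. For small $t$, the net number of particles that cross the origin by time $Nt$ is thus at most $(a_0t+o(1))N$. The Kru\v zkov solution predicts $Nt\max j$, which is larger if $a_0<\max j$. Diffusive-dispersive approximations of~\eqref{e.cl} behave in the same way: their limits satisfy one entropy inequality but not all of them~\cite{HayesLeFloch}.

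\subsection{Precise statements: local equilibrium and the Euler limit}

For a field $F(t,x)$ on $[0,\infty)\times\T_N$ and a fixed $T>0$, set
\[
	F^\ell(t,x)=\frac1\ell\sum_{y=1}^\ell F(t,x+y)
	\quad\text{and}\quad
	\|F\|=\frac1{N^2}\int_0^{TN}\sum_{x\in\T_N}|F(t,x)|\,dt.
\]
We identify a local function $g$ with the field $g_x(\eta_t)$, and $\eta$ with the field $\eta_t(x)$.

\begin{Theorem}\label{t.main}
Assume {\rm (A1)--(A3)}. Fix a local function $g$ and $T,M,\gamma>0$. There are $\ell_0$ and $\alpha>0$ such that, for all large $N$ and every initial law,
\[
	\P\Big(\max_{\ell_0\leq\ell,\ell'\leq\alpha N}\big\|g^\ell-\hat g(\eta^{\ell'})\big\|>\gamma\Big)\leq e^{-MN}.
\]
\end{Theorem}

The choice $g(\eta)=\eta(0)$ gives the two-block estimate, and $\ell=\ell'$ of order $N$ gives the replacement lemma. The macroscopic consequences are as follows, with $\T=\R/\Z$.

\begin{Theorem}\label{t.limit}
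Assume {\rm (A1)--(A3)}, and suppose that $N^{-1}\sum_x\eta_0(x)\delta_{x/N}$ converges weakly, in probability, to $\rho_0(x)\,dx$. Let $\ell_N\to\infty$ with $\ell_N/N\to0$. Then the laws of
\[
	(t,x)\mapsto\eta^{\ell_N}(Nt,\lfloor Nx\rfloor)
\]
are tight in the norm topology of $L^1((0,T)\times\T)$. Every limit point $\rho$ has the following properties almost surely.
\begin{itemize}
	\item[(i)] It is a weak solution of~\eqref{e.cl} with initial datum $\rho_0$.
	\item[(ii)] It satisfies~\eqref{e.second} in the sense of distributions on $(0,T)\times\T$.
	\item[(iii)] Let $\bar h$ be a Lipschitz function with $\partial_x\bar h=\rho$ and $\partial_t\bar h=-j(\rho)$. Outside a set of Hausdorff dimension at most one, every blow-up limit of $\bar h$ is affine.
\end{itemize}
\end{Theorem}

Part (iii) says that shocks, of whatever kind, occupy a set of dimension at most one in space-time. No assumption is made on the entropy of the initial law.

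\subsubsection{Previous results}

Euler limits beyond shocks go back to Rost~\cite{Rost} and rest on monotonicity. Rezakhanlou~\cite{Rezakhanlou} treats attractive systems with product invariant measures in any dimension. Bahadoran, Guiol, Ravishankar, and Saada~\cite{BGRS,BGRS2} treat one-dimensional attractive systems without convexity and without explicit invariant measures; see~\cite{SSS} for a recent case. One can also ask for monotonicity of the height function~\cite{Seppalainen,Rezakhanlou2}. These works identify the limit as the Kru\v zkov solution, which is more than Theorem~\ref{t.limit} gives, but their hypothesis is restrictive. The rates~\eqref{e.KLS}, for instance, are attractive only if $a=b=0$, and they preserve the order of heights only if $|a|\leq b$. The lack of a theory beyond shocks for~\eqref{e.KLS} is pointed out by Bal\'azs, Nagy, T\'oth, and T\'oth~\cite{BNTT}.

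Without monotonicity, Yau's relative entropy method~\cite{Yau} applies as long as the solution of~\eqref{e.cl} is smooth. Past that time, the results nearest to ours are due to Fritz~\cite{Fritz} and to Fritz and T\'oth~\cite{FritzToth}. They use compensated compactness and even handle some systems. However, they modify the dynamics by speeding up its symmetric part, in~\cite{FritzToth} by a factor much larger than $\sqrt N$. Here the rates are fixed.

For the totally asymmetric simple exclusion process, Jensen~\cite{Jensen} and Varadhan~\cite{Varadhan} showed that deviations from the set of weak solutions are superexponentially unlikely. Theorem~\ref{t.main} supplies the corresponding replacement estimate for the whole class (A1)--(A3). Its diffusive counterpart is in~\cite{GPV,KOV}.

\subsubsection{Generalizations and open questions}

We do not prove that the limit point is unique. For a strictly convex flux, one strictly convex entropy is known to select the Kru\v zkov solution~\cite{Panov,DOW2}. For a general flux, the example above shows that a different selection rule is needed, and we do not know what it is.

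The Gibbs property is used to make the time reversal of~\eqref{e.L} a lattice gas of the same kind, and to control canonical measures. Gases with unknown invariant measures are outside the scope of the proof. So are higher dimensions, where there is no height function.

\subsection{Precise statements: flatness of the height function}

Both theorems come from one estimate on the stationary process. Extend $\eta_t$ periodically to $\Z$. The {\em height function} $h(t,x)$ is determined by $h(0,0)=0$, by
\[
	h(t,x)-h(t,x-1)=\eta_t(x),
\]
and by the rule that $h(t,x)$ decreases (increases) by one when a particle crosses the bond $(x,x+1)$ to the right (left).

A {\em square} of side $r$ is a set $Q=(n,x)+\{0,\dots,r\}^2\subset\Z^2$, with time as the first coordinate. A function $G$ is {\em $\eps$-flat} on $Q$ if there is $\rho\in[0,1]$ such that
\begin{equation}\label{e.flat}
	|G(n+k,x+y)-G(n,x)-\rho y+j(\rho)k|\leq\eps r
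	\qquad\text{for all }k,y\in\{0,\dots,r\}.
\end{equation}
Squares {\em do not overlap} if the open squares they span are disjoint in $\R\times(\R/N\Z)$. Let $\Peq$ be the law of the stationary process $(\eta_t)_{t\in\R}$ with marginal $\nu_N$.

\begin{Theorem}\label{t.flat}
Assume {\rm (A1)--(A3)}. For each $\eps>0$ there is $\kappa>0$ with the following property. If $1/\kappa\leq r\leq\kappa N$ and $Q_1,\dots,Q_m$ are non-overlapping squares of side $r$, then
\[
	\Peq\big(h\text{ is $\eps$-flat on none of }Q_1,\dots,Q_m\big)\leq e^{-\kappa rm}.
\]
\end{Theorem}

The point is that the costs add up even when the squares lie at different times. This is an effect of the nonlinearity of $j$.

\subsection{Organization of the paper}

Section~\ref{s.strategy} explains the method on a model equation, and Section~\ref{s.setup} collects facts about the equilibrium measures and the dynamics. In Section~\ref{s.main}, Theorems~\ref{t.flat} and~\ref{t.main} are reduced to one probabilistic and one deterministic proposition. These are proved in Sections~\ref{s.action} and~\ref{s.flat}. Theorem~\ref{t.limit} is proved in Section~\ref{s.limit}, and the remaining lemmas in Section~\ref{s.technical}.

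\subsection{Notation}

Constants $C$, and those implied by $\lesssim$ and $O(\cdot)$, may depend on $c$, $U$, $T$, and the local function at hand. Other dependence is indicated. The letter $\kappa$ denotes small positive constants that may change from one statement to the next. For an interval $B$ of sites, $H_B$ is the sum of the $U_x$ that depend only on sites in $B$. We write $\nabla G(n,x)=G(n,x)-G(n,x-1)$, and $\Ent(\cdot|\cdot)$ for relative entropy.

\section{The strategy of the proof}\label{s.strategy}

This section is heuristic, and nothing later depends on it.

\subsection{A model equation}

Take a solution of $u_t+j(u)_x=u_{xx}+u_{xxx}$ on a circle of length $N$ up to time $N$. Suppose that $u$ and its derivatives are bounded. There is no comparison principle, but the energy identity gives $\iint u_x^2\lesssim N$. A primitive $h$ of $u$ satisfies
\[
	h_t+j(h_x)=e,\qquad e=u_x+u_{xx},
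\]
and $|e|$ exceeds a given $\delta$ only on a set of area $O_\delta(N)$.

For the Hamilton--Jacobi equation $h_t+j(h_x)=0$, errors accumulate only along paths of bounded speed. To move $h$ away from the viscosity solution on a square of side $r$, the set $\{|e|>\delta\}$ must therefore fill a fixed fraction of some path of length $r$. This can happen in only $O_\delta(N/r)$ of the $(N/r)^2$ squares.

The bound on $|e|$ does not see the direction of time. On the other squares, $h$ is thus close to a viscosity solution both forward and backward in time. An entire solution with this property has no shocks in either direction, so its characteristics are parallel and it is affine.

\subsection{The main ideas for the lattice gas}

\subsubsection*{Thermal defects}
After averaging over $\ell$ sites, the residual $e$ is still large on a fraction $e^{-\kappa\ell}$ of space-time, even in equilibrium. That is an area of order $N^2$. On the other hand, keeping a defect alive costs at least $e^{-o(\ell)}$ per unit time. The gap between these two numbers lets us sum over all paths, so thermal defects do not line up.

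\subsubsection*{From flat squares to two blocks}
Flatness allows the density to change by $\eps$ at each of $\log N$ dyadic scales. However, the averages of the density and of the current over nested squares form a martingale in the plane. Flatness keeps this martingale near the graph of $j$, and a martingale with small steps cannot travel along a curved graph.

\subsubsection*{The second law}
Invariance of $\nu_N$ gives an entropy inequality for the whole circle. To localize it to an interval, we replace the configuration outside that interval by a staircase of equilibria with small steps. The staircase carries entropy from one end of the interval to the other and dissipates almost none.

\section{Equilibrium measures and the dynamics}\label{s.setup}

\subsection{Gibbs measures}

Add a constant to $U$ so that $p(0)=0$. Then $\log\nu_N=-H_N+O(1)$. In particular, for any initial law and any event determined by $(\eta_t)_{t\geq0}$,
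\begin{equation}\label{e.change}
	\P(\cdot)\leq e^{CN}\Peq(\cdot).
\end{equation}
For $B=\{1,\dots,\ell\}$, let $Z_{\ell,n}$ be the sum of $e^{-H_B(\zeta)}$ over $\zeta\in\{0,1\}^B$ with $|\zeta|=n$. A {\em canonical measure} on $B$ is the Gibbs measure conditioned on the configuration outside $B$ and on the number of particles in $B$. The next two lemmas are essentially standard. Short proofs are in Section~\ref{s.technical}.

\begin{Lemma}\label{l.gibbs}
Let $g$ be local and $\delta>0$.
\begin{itemize}
	\item[(a)] The function $\hat g$ is real analytic on the closed interval $[0,1]$. The function $s$ is convex and continuous on $[0,1]$ and smooth on $(0,1)$, and $s'(\rho)-\log\frac{\rho}{1-\rho}$ is bounded.
	\item[(b)] For $\rho\in(0,1)$ and $\lambda=s'(\rho)$, we have $\log\nu^\rho(\eta|_B=\zeta)=\lambda|\zeta|-H_B(\zeta)-\ell p(\lambda)+O_\rho(1)$.
	\item[(c)] As $\ell\to\infty$, we have $\max_n|\ell^{-1}\log Z_{\ell,n}+s(n/\ell)|\to0$.
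	\item[(d)] There is $\kappa>0$ such that, for large $\ell$, the event $|g^\ell(0)-\hat g(\eta^\ell(0))|>\delta$ has probability at most $e^{-\kappa\ell}$ under every canonical measure on $B$.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{l.poincare}
For $\ell\geq2$, every canonical measure $\pi$ on $B$ satisfies
\[
	\operatorname{Var}_\pi(F)\leq e^{C(\log\ell)^2}\sum_{x=1}^{\ell-1}\int\big(F(\eta^{x,x+1})-F(\eta)\big)^2\,d\pi.
\]
\end{Lemma}

The optimal constant is of order $\ell^2$~\cite{LuYau}, but this weaker bound is enough here.

Since $j(0)=j(1)=0$, assumption (A3) and Lemma~\ref{l.gibbs}(a) show that $j''$ has finitely many zeros. We fix an integer $V>\max|j'|$ and extend $j$ smoothly to $\R$ with $|j'|\leq V$.

\subsection{Dirichlet form, time reversal, and clocks}

Let $D_x(F)=\int(F(\eta^{x,x+1})-F(\eta))^2\,d\nu_N$. By (A1) and (A2), there is $c_0>0$ with
\begin{equation}\label{e.dirichlet}
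	-\int F\,LF\,d\nu_N=\frac12\sum_x\int c_x\big(F(\eta^{x,x+1})-F(\eta)\big)^2\,d\nu_N\geq c_0\sum_xD_x(F).
\end{equation}
If $f_t$ is the density of the law of $\eta_t$ with respect to $\nu_N$, the usual entropy production bound~\cite[Appendix~1]{KipnisLandim} gives
\begin{equation}\label{e.production}
	\int_0^\infty\sum_xD_x(\sqrt{f_t})\,dt\lesssim\Ent(f_0\nu_N|\nu_N)\lesssim N.
\end{equation}

Under $\Peq$, the reversed process is again of the form~\eqref{e.L}, with the local rate
\[
	c^*(\eta)=c(\eta^{0,1})\,\nu_N(\eta^{0,1})/\nu_N(\eta).
\]
It satisfies (A1)--(A3). Its flux is $-j$, and its height function is $h(-t,x)$.

We construct the process from independent Poisson clocks of rate $\bar c=\max c$, one for each bond. A ring at $(x,x+1)$ produces an exchange if an independent uniform mark is below $c_x/\bar c$. Two copies run with the same clocks and marks have finite speed of propagation: there is a constant $W$ such that, if they agree initially on an interval, then with probability tending to one as $t\to\infty$ they agree up to time $t$ at all of its sites farther than $Wt/2$ from its ends.

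The process
\begin{equation}\label{e.mart}
	\mathcal M(t,x)=h(t,x)-h(0,x)+\int_0^tJ_x(\eta_{t'})\,dt'
\end{equation}
is a martingale with variance at most $\bar ct$. Its jumps are $\pm1$, and different bonds never jump together. The exponential martingale and the bound $e^b-1-b\leq b^2$ therefore give
\begin{equation}\label{e.expmart}
	\E\exp\Big(\sum_{n,x}b_{n,x}\big(\mathcal M(n+1,x)-\mathcal M(n,x)\big)\Big)\leq\exp\Big(\bar c\sum_{n,x}b_{n,x}^2\Big)
\end{equation}
for any finitely supported deterministic array with $|b_{n,x}|\leq1$.

Finally, $\nu^\rho$ is invariant for the process on $\Z$, because it is a limit of invariant measures proportional to $e^{\lambda|\eta|}\nu_N$. For that stationary process,
\begin{equation}\label{e.lln}
	t^{-1}\big(h(0,0)-h(t,0)\big)\to j(\rho)\quad\text{in probability.}
\end{equation}
To see this, average~\eqref{e.mart} over $\ell$ sites, use $|h^\ell-h|\leq\ell$, and note that $\int|J^\ell-j(\rho)|\,d\nu^\rho\to0$ as $\ell\to\infty$.

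\section{The main propositions and the proof of the main theorem}\label{s.main}

\subsection{Residuals and the action of a square}

For $G:\Z^2\to\R$, the forward and backward residuals are
\[
\begin{split}
	e^+(n,x)&=G(n+1,x)-G(n,x)+j(\nabla G(n,x)),\\
	e^-(n,x)&=G(n,x)-G(n+1,x)-j(\nabla G(n+1,x)).
\end{split}
\]
Thus $e^-$ is the forward residual of $G(-n,x)$ for the flux $-j$. Let $Q=(n_0,x_0)+\{0,\dots,R\}^2$. A {\em path} in $Q$ is a sequence $(x_n)_{n_0\leq n<n_0+R}$ with $(n,x_n)\in Q$ and $|x_{n+1}-x_n|\leq V$. The {\em action} of $G$ in $Q$ is
\[
	\cA(G,Q)=\max_\pm\cA^\pm(G,Q),
	\qquad
	\cA^\pm(G,Q)=\max_{\text{paths in }Q}\ \sum_n|e^\pm(n,x_n)|.
\]
We apply this to $G=h^\ell$, for which $\nabla G=\eta^\ell$.

\subsection{The main propositions and lemmas}

The first proposition contains the probability. It is proved in Section~\ref{s.action}.

\begin{Proposition}\label{p.action}
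For each $\delta>0$ and each sufficiently large $\ell$, there is $\kappa>0$ with the following property. If $1/\kappa\leq R<N$ and $Q_1,\dots,Q_m$ are squares of side $R$ that are disjoint in $\Z\times\T_N$, then
\[
	\Peq\big(\cA(h^\ell,Q_i)>2\delta R\text{ for all }i\big)\leq e^{-\kappa Rm}.
\]
\end{Proposition}

The second is deterministic and is proved in Section~\ref{s.flat}. For odd $\Lambda$, let $\Lambda Q$ be the square with the same center as $Q$ and $\Lambda$ times its side.

\begin{Proposition}\label{p.flat}
For each $\eps>0$ there is an odd integer $\Lambda$ with the following property. Let $Q$ have side $r\geq\Lambda$. Suppose that $G:\Z^2\to\R$ satisfies
\[
	0\leq\nabla G\leq1,\qquad|\nabla\nabla G|\leq1/\Lambda,\qquad\cA(G,\Lambda Q)\leq r/\Lambda.
\]
Then $G$ is $\eps$-flat on $Q$.
\end{Proposition}

The passage across scales uses the following lemma, proved in Section~\ref{s.technical}.

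\begin{Lemma}\label{l.martingale}
There is a function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that the following holds for all $n$. Let $(u_k,v_k)_{0\leq k\leq n}$ be a martingale in $[0,1]\times\R$ with $|u_{k+1}-u_k|\leq\delta$ and $|v_k-j(u_k)|\leq\delta$ for all $k$. Then $\E|u_n-u_0|\leq\omega(\delta)$.
\end{Lemma}

\subsection{Proof of the flatness estimate: Theorem~\ref{t.flat}}

\begin{proof}
Take $\Lambda$ from Proposition~\ref{p.flat} with $\eps/2$ in place of $\eps$. Put $\delta=1/(2\Lambda^2)$, and fix $\ell\geq\Lambda$ large enough for Proposition~\ref{p.action}. Then $0\leq\nabla h^\ell\leq1$ and $|\nabla\nabla h^\ell|\leq1/\Lambda$.

Let $r\geq\max\{\Lambda,4\ell/\eps\}$ and $\Lambda r<N$. Suppose $h$ is not $\eps$-flat on $Q_i$. Since $|h-h^\ell|\leq\ell$, the function $h^\ell$ is not $(\eps/2)$-flat there, and so
\[
	\cA(h^\ell,\Lambda Q_i)>r/\Lambda=2\delta\Lambda r.
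\]
Each $\Lambda Q_i$ meets at most $C\Lambda^2$ of the others in $\Z\times\T_N$. We can therefore select at least $m/(C\Lambda^2)$ of them that are disjoint. Proposition~\ref{p.action} applies to these with $R=\Lambda r$, and the theorem follows after decreasing $\kappa$.
\end{proof}

\subsection{Proof of the main result: Theorem~\ref{t.main}}

\begin{proof}
By~\eqref{e.change}, and since $M$ is arbitrary, we may work under $\Peq$. It suffices to take $\gamma$ small and to obtain the bound $C\gamma$ in place of $\gamma$. Fix $\eps$ with $\omega(8V\eps)\leq\gamma$, and take $\kappa$ from Theorem~\ref{t.flat}. Call a square {\em rough} if $h$ is not $\eps$-flat on it.

\step{Step one: counting rough squares.}
Let $M'=2(M+1)/\kappa$. Let $r\geq1/\gamma$ be a large power of two, independent of $N$, and let $R$ be the largest power of two below $\gamma N/(1+M')$. Tile $[0,(T+1)N]\times[0,N]$, starting from the origin, with as many squares of side $R$ as fit. Subdivide them dyadically down to side $r$. Let $b_d$ be the number of rough squares of side $d$ in this family, and put
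\[
	m_d=\Big\lceil\frac{N^2}{d^2}\Big(\frac1d+\frac{M'd}{N}\Big)\Big\rceil.
\]
There are at most $(T+1)N^2/d^2$ squares of side $d$. If $r$ is large, Theorem~\ref{t.flat} and the bound $\binom nm\leq(en/m)^m$ give
\[
	\Peq(b_d\geq m_d)\leq\big(e(T+1)d\,e^{-\kappa d}\big)^{m_d}\leq e^{-\kappa dm_d/2}\leq e^{-(M+1)N}.
\]
Hence, outside an event of probability $Ne^{-(M+1)N}$,
\begin{equation}\label{e.count}
	\sum_{r<d\leq R}\frac{b_dd^2}{N^2}\leq\frac1r+\frac{2M'R}N\leq3\gamma,
\end{equation}
where the sum is over powers of two.

\step{Step two: comparing the scales $r$ and $R$.}
The {\em cells} of $Q=(n,x)+\{0,\dots,d\}^2$ are the points $(n',x')$ with $n\leq n'<n+d$ and $x<x'\leq x+d$. Let $u_Q$ and $v_Q$ be the averages, over these cells, of $\nabla h(n',x')$ and of $h(n',x')-h(n'+1,x')$. Both sums telescope. So if~\eqref{e.flat} holds on $Q$, and $Q'$ is $Q$ or one of its four children, then $|u_{Q'}-\rho|\leq4\eps$ and $|v_{Q'}-j(\rho)|\leq4\eps$. It follows that
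\begin{equation}\label{e.children}
	|u_{Q'}-u_Q|\leq8V\eps
	\quad\text{and}\quad
	|v_{Q'}-j(u_{Q'})|\leq8V\eps.
\end{equation}

Fix the trajectory of the gas and a square $Q_0$ of side $R$. Pick one of its cells uniformly at random, and let $Q_0\supset Q_1\supset\cdots$ be the dyadic squares that have this cell. Then $(u_{Q_k},v_{Q_k})$ is a martingale. Stop it at the first square that is rough or has side $r$. If $Q_0$ is not rough, \eqref{e.children} shows that Lemma~\ref{l.martingale} applies to the stopped martingale. The cells for which it stops early are counted by~\eqref{e.count}.

Define $\bar u_d(t,x)=u_Q$, where $Q$ is the square of side $d$ having the cell $(\lfloor t\rfloor,x)$. Set $\bar u_d=0$ on the strip of width less than $R$ that the tiling misses. We have shown that
\begin{equation}\label{e.rR}
	\|\bar u_r-\bar u_R\|\leq(T+1)\omega(8V\eps)+3\gamma\lesssim\gamma.
\end{equation}

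\step{Step three: from squares to spatial blocks.}
Let $\cN$ be the number of rings, up to time $(T+1)N$, at the bonds $(x,x+1)$ with $x\in r\Z\cap[0,N]$. This is a Poisson variable, and $\cN\lesssim N^2/r$ outside an event of probability $e^{-N^2/r}$.

Let $n$ be a multiple of $r$, let $t\in[n,n+r)$, and let $x<x'$ be multiples of $r$ in the tiled region. By conservation of particles,
\[
	\Big|\sum_{x<y\leq x'}\big(\eta_t(y)-\bar u_r(t,y)\big)\Big|
\]
is at most the number of rings at $x$ and $x'$ during $(n,n+r]$. Any block in the tiled region differs from such an interval by at most $2r$ sites. For $r/\gamma\leq\ell\leq\gamma R$, we deduce that
\[
	\|\eta^\ell-\bar u_r^\ell\|\lesssim\frac r\ell+\frac{r^2\cN}{\ell N^2}+\frac RN\lesssim\gamma.
\]
Block averaging contracts $\|\cdot\|$, and $\|\bar u_R^\ell-\bar u_R\|\lesssim\ell/R$. Together with~\eqref{e.rR}, this gives
\begin{equation}\label{e.twoblock}
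	\|\eta^\ell-\bar u_R\|\lesssim\gamma
	\qquad\text{for all }\ell\in[r/\gamma,\gamma R].
\end{equation}

\step{Step four: general local functions.}
Fix a large $\ell_1\geq r/\gamma$. By Lemma~\ref{l.oneblock} below and Markov's inequality, $\|g^{\ell_1}-\hat g(\eta^{\ell_1})\|\lesssim\gamma$ outside an event whose probability is exponentially small in $N^2$. Since $\hat g$ is Lipschitz, \eqref{e.twoblock} yields $\|g^{\ell_1}-\hat g(\bar u_R)\|\lesssim\gamma$.

For $\ell,\ell'\in[\ell_1/\gamma,\gamma R]$, average this bound over $\ell$ sites. Since $(g^{\ell_1})^\ell=g^\ell+O(\gamma)$, we find $\|g^\ell-\hat g(\bar u_R)\|\lesssim\gamma$. One more use of~\eqref{e.twoblock} replaces $\bar u_R$ by $\eta^{\ell'}$. For large $N$, the excluded events have total probability at most $e^{-MN}$.
\end{proof}

\section{The cost of a large action: Proposition~\ref{p.action}}\label{s.action}

Throughout this section, $N\geq3\ell$ and $\Gamma$ is an arbitrary finite subset of $\Z\times\T_N$. We start with a one-block estimate that keeps track of both the cost and the density of defects.

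\begin{Lemma}\label{l.oneblock}
Fix a local $g$ and $\delta>0$, and let $\chi_x$ be the indicator of $|g^\ell(x)-\hat g(\eta^\ell(x))|>\delta$. There is $\kappa>0$ such that, for all large $\ell$,
\[
	\Eeq\exp\Big(e^{-\sqrt\ell}\sum_{(n,x)\in\Gamma}\int_n^{n+1}\chi_x(\eta_t)\,dt\Big)\leq\exp\big(e^{-\kappa\ell}|\Gamma|\big).
\]
\end{Lemma}

\begin{proof}
Let $\Gamma_n=\{x:(n,x)\in\Gamma\}$ and $Y_n=e^{-\sqrt\ell}\sum_{x\in\Gamma_n}\chi_x$. By the Feynman--Kac formula, the expectation is at most the product of the norms of $e^{L+Y_n}$ on $L^2(\nu_N)$. By~\eqref{e.dirichlet}, the logarithm of the $n$th norm is at most
\begin{equation}\label{e.FK}
	\sup\Big\{\int Y_nF^2\,d\nu_N-c_0\sum_yD_y(F)\ :\ \int F^2\,d\nu_N=1\Big\}.
\end{equation}
Let $\Pi_xF$ be the average of $F$ under the canonical measure on $\{x+1,\dots,x+\ell\}$. Lemmas~\ref{l.gibbs}(d) and~\ref{l.poincare} give
\[
\begin{split}
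	\int\chi_xF^2\,d\nu_N
	&\leq2\int(\Pi_x\chi_x)(\Pi_xF)^2\,d\nu_N+2\int(F-\Pi_xF)^2\,d\nu_N\\
	&\leq2e^{-\kappa\ell}+2e^{C(\log\ell)^2}\sum_{y=x+1}^{x+\ell-1}D_y(F).
\end{split}
\]
Each bond appears for at most $\ell$ values of $x$, and $2\ell e^{C(\log\ell)^2-\sqrt\ell}\leq c_0$ for large $\ell$. Thus~\eqref{e.FK} is at most $e^{-\kappa\ell}|\Gamma_n|$.
\end{proof}

\begin{Lemma}\label{l.residual}
Fix $\delta>0$. Let $e^+$ be the forward residual of $h^\ell$, and put $\theta=e^{-2\sqrt\ell}$. There is $\kappa>0$ such that, for all large $\ell$,
\[
	\Eeq\exp\Big(\theta\sum_{(n,x)\in\Gamma}\big(|e^+(n,x)|-\delta\big)^+\Big)\leq\exp\big(e^{-\kappa\ell}|\Gamma|\big).
\]
\end{Lemma}

\begin{proof}
Set $\delta'=\delta/3$ and $\Delta(n,x)=\mathcal M^\ell(n+1,x)-\mathcal M^\ell(n,x)$. By~\eqref{e.mart},
\[
	e^+(n,x)=\Delta(n,x)-\int_n^{n+1}\big(J^\ell(t,x)-j(\eta^\ell(n,x))\big)\,dt.
\]
Let $\cN(n,x)$ count the rings during $(n,n+1]$ at the bonds $(x,x+1)$ and $(x+\ell,x+\ell+1)$. On that time interval, $\eta^\ell(\cdot,x)$ varies by at most $\cN(n,x)/\ell$. Hence $(|e^+|-\delta)^+\leq X_1+X_2+X_3$, where
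\[
	X_1=C\int_n^{n+1}\chi_x(\eta_t)\,dt,
	\qquad X_2=(|\Delta|-\delta')^+,
	\qquad X_3=(V\cN/\ell-\delta')^+,
\]
and $\chi_x$ is defined with $J$ and $\delta'$. By H\"older's inequality, it suffices to bound $\Eeq\exp(3\theta\sum_\Gamma X_i)$ for each $i$. The case $i=1$ is Lemma~\ref{l.oneblock}.

For $i=2,3$, split $\Gamma$ into $2\ell+1$ classes so that, within each class, the sets $\{n\}\times\{x,\dots,x+\ell\}$ are disjoint. We have $3\theta(2\ell+1)\leq1$ for large $\ell$. By H\"older's inequality again, it is enough to show that
\begin{equation}\label{e.class}
	\Eeq\prod_{(n,x)\in\Gamma'}e^{X_i(n,x)}\leq(1+Ce^{-\kappa\ell})^{|\Gamma'|}
\end{equation}
for each class $\Gamma'$.

For $i=3$, the factors are independent, and $e^{X_3}\leq1+e^{\cN-\delta'\ell/V}$ when $\ell\geq V$. Since $\cN$ is Poisson with mean $2\bar c$, \eqref{e.class} follows. For $i=2$, let $\beta=\min\{1,\delta'/(2\bar c)\}$. When $\beta\ell\geq1$,
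\[
	e^{X_2}\leq1+e^{\beta\ell(\Delta-\delta')}+e^{\beta\ell(-\Delta-\delta')}.
\]
Expand the product. By~\eqref{e.expmart}, a term with $k$ nontrivial factors has expectation at most
\[
	e^{k\ell(\bar c\beta^2-\beta\delta')}\leq e^{-k\ell\beta\delta'/2}.
\]
Summing these terms gives~\eqref{e.class}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.action}]
Let $K=\lceil\theta^{-2}\rceil$. Given a path in a square $Q$ of side $R$, record $\lfloor x_n/K\rfloor$ at the times $n_0,n_0+K,n_0+2K,\dots$ There are at most $(R+1)(2V+3)^{R/K}$ possible records. All paths with a given record lie in one subset of $Q$, a tube, with at most $CKR$ points.

If $\cA^+(h^\ell,Q)>2\delta R$, then the sum of $(|e^+|-\delta)^+$ over some tube exceeds $\delta R$. Choose a tube in each of $m'$ of the squares, and apply Lemma~\ref{l.residual} to their union. Summing over the choices, the probability that all $m'$ squares have $\cA^+>2\delta R$ is at most
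\[
	\Big[(R+1)(2V+3)^{R/K}\exp\big(CKe^{-\kappa\ell}R-\theta\delta R\big)\Big]^{m'}.
\]
Both $1/K$ and $Ke^{-\kappa\ell}$ are $o(\theta)$ as $\ell\to\infty$. So for $\ell$ large, and then $R$ large, this is at most $e^{-\theta\delta Rm'/2}$.

The same bound holds for $\cA^-$, by applying it to the reversed process. On the event in the proposition, one of the two signs occurs in at least $m/2$ squares. Its probability is therefore at most $2^{m+1}e^{-\theta\delta Rm/4}$, which proves the claim for large $R$.
\end{proof}

\section{Small action implies flatness: Proposition~\ref{p.flat}}\label{s.flat}

We use one classical fact. If $G$ is a Lipschitz viscosity solution of
\begin{equation}\label{e.HJ}
	\partial_tG+j(\partial_xG)=0
\end{equation}
on $(t_0,\infty)\times\R$, then $\partial_xG$ is a Kru\v zkov entropy solution of~\eqref{e.cl}. Indeed, both are limits of the same viscous approximation~\cite{CrandallLions,Kruzhkov}; see also~\cite{KarlsenRisebro}. The following Liouville theorem uses the kinetic formulation of~\cite{LPT}, in the manner of~\cite{DOW1}.

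\begin{Lemma}\label{l.liouville}
Let $G$ be Lipschitz on $\R^2$ with $0\leq\partial_xG\leq1$. Suppose that $G$ is a viscosity solution of~\eqref{e.HJ}, and that $G(-t,x)$ is a viscosity solution of~\eqref{e.HJ} with $-j$ in place of $j$. Then $G(t,x)=G(0,0)+\rho x-j(\rho)t$ for some $\rho\in[0,1]$.
\end{Lemma}

\begin{proof}
Let $u=\partial_xG$. The forward and backward entropy inequalities for $(u-k)^+$ combine into the identity
\[
	\partial_t\int_k^1\1_{\{u>v\}}\,dv+\partial_x\int_k^1j'(v)\1_{\{u>v\}}\,dv=0
	\qquad\text{for all }k\in(0,1).
\]
Differentiating from the right in $k$ gives $(\partial_t+j'(k)\partial_x)\1_{\{u>k\}}=0$. Up to a null set, $\{u>k\}$ is thus a union of lines of speed $j'(k)$, and so is its complement.

Suppose $u$ is not constant. Since $j'$ is constant on no interval, there are $k<k'$ strictly between the essential infimum and supremum of $u$ with $j'(k)\neq j'(k')$. The sets $\{u\leq k\}$ and $\{u>k'\}$ have positive measure and consist of lines in two different directions. They must then meet in a set of positive measure, which is impossible. Hence $u$ is a constant $\rho$, and~\eqref{e.HJ} gives $\partial_tG=-j(\rho)$.
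\end{proof}

The passage to the limit below follows the argument of Barles and Souganidis~\cite{BarlesSouganidis} for monotone schemes. The gas itself is not monotone. The monotone scheme is an auxiliary one, which $G$ solves up to its residual.

\begin{proof}[Proof of Proposition~\ref{p.flat}]
Suppose the claim fails for some $\eps$. Then there are counterexamples $(G,Q,r)$ along a sequence $\Lambda\to\infty$. We may assume that $Q=\{0,\dots,r\}^2$ and $G(0,0)=0$. Using constant paths, we find that on $\Lambda Q$
\[
	|G(n',x')-G(n,x)|\leq|x'-x|+|n'-n|\max_{[0,1]}|j|+r/\Lambda.
\]
Along a subsequence, the functions $r^{-1}G(\lfloor rt\rfloor,\lfloor rx\rfloor)$ therefore converge locally uniformly on $\R^2$ to a Lipschitz function $\bar G$ with $0\leq\partial_x\bar G\leq1$.

We claim that $\bar G$ is a viscosity solution of~\eqref{e.HJ}. Consider the Lax--Friedrichs operator
\[
	\mathcal SG(n,x)=\frac{G(n,x+V)+G(n,x-V)}2-j\Big(\frac{G(n,x+V)-G(n,x-V)}{2V}\Big).
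\]
It commutes with the addition of constants, and it is nondecreasing in both values because $|j'|\leq V$. Hence
\begin{equation}\label{e.monotone}
	\mathcal SG(n,x)-\mathcal SG'(n,x)\leq\max_\pm\,(G-G')(n,x\pm V)
\end{equation}
for any $G'$. The bound on $\nabla\nabla G$ gives
\begin{equation}\label{e.scheme}
	G(n+1,x)=\mathcal SG(n,x)+e^+(n,x)+O(1/\Lambda).
\end{equation}

Let $\psi$ be smooth, and let $\bar G-\psi$ have a local maximum at $(t_0,x_0)$. Suppose that $\partial_t\psi+j(\partial_x\psi)\geq2a>0$ near this point. Set $\psi_r(n,x)=r\psi(n/r,x/r)$ and $w=G-\psi_r$. When $(n,x)/r$ is near $(t_0,x_0)$, Taylor's formula gives $\psi_r(n+1,x)\geq\mathcal S\psi_r(n,x)+2a-o(1)$. With~\eqref{e.monotone} and~\eqref{e.scheme}, we obtain, for large $\Lambda$,
\[
	w(n+1,x)\leq\max_\pm w(n,x\pm V)+|e^+(n,x)|-a.
\]
Fix a small $\tau>0$. Start at $(\lfloor rt_0\rfloor,\lfloor rx_0\rfloor)$ and iterate this inequality $\lfloor\tau r\rfloor$ times, each time moving to the maximizing point. The residuals are collected along part of a path in $\Lambda Q$, so they total at most $r/\Lambda$. Dividing by $r$ and passing to the limit,
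\[
	(\bar G-\psi)(t_0,x_0)\leq\max_{|y-x_0|\leq V\tau}(\bar G-\psi)(t_0-\tau,y)-a\tau.
\]
This contradicts the local maximum, so $\bar G$ is a subsolution. Exchanging the roles of $G$ and $\psi_r$ shows that it is a supersolution.

The same argument, with $e^-$ and $-j$, applies to $\bar G(-t,x)$. By Lemma~\ref{l.liouville}, $\bar G(t,x)=\rho x-j(\rho)t$. But then $G$ is $\eps$-flat on $Q$ far along the subsequence, a contradiction.
\end{proof}

\section{The limit points: Theorem~\ref{t.limit}}\label{s.limit}

\subsection{Compactness, the equation, and the singular set}

Let $h_N(t,x)=N^{-1}h(Nt,Nx)$, interpolated linearly between integer points. It is $1$-Lipschitz in $x$. Its time increments are bounded by clock counts, and so by $\bar c|t-t'|+o(1)$, uniformly and in probability. Thus the laws of $h_N$ are tight for the locally uniform topology, and their limits are carried by Lipschitz functions.

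Fix a convergent subsequence. By Skorokhod's theorem, we may place the processes and their clocks on one probability space so that $h_N\to\bar h$ almost surely. Put $\rho=\partial_x\bar h$.

For fixed $\alpha>0$, the block density $\eta^{\lfloor\alpha N\rfloor}(Nt,\lfloor Nx\rfloor)$ converges uniformly to $\alpha^{-1}\int_x^{x+\alpha}\rho(t,y)\,dy$. This tends to $\rho$ in $L^1$ as $\alpha\to0$. Theorem~\ref{t.main} then gives, for each local $g$,
\begin{equation}\label{e.strong}
	\lim_{\ell\to\infty}\limsup_{N\to\infty}\ \E\int_0^T\!\!\int_\T\big|g^\ell(Nt,\lfloor Nx\rfloor)-\hat g(\rho(t,x))\big|\,dx\,dt=0,
\end{equation}
and likewise with $\ell=\ell_N$. Taking $g(\eta)=\eta(0)$ proves tightness in $L^1$ and shows that every limit point arises in this way.

\begin{proof}[Proof of Theorem~\ref{t.limit}(i) and (iii)]
Average~\eqref{e.mart} over $\ell_N$ sites, divide by $N$, and use~\eqref{e.strong} with $g=J$. This gives $\partial_t\bar h=-j(\rho)$ almost everywhere. Also, $\partial_x\bar h(0,\cdot)=\rho_0$. Together these are (i).

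For (iii), fix $\eps>0$ and a large integer $k$. Consider the squares of side $4\lfloor2^{-k}N\rfloor$ in $[0,TN]\times[-N,2N]$ with corners in $\lfloor2^{-k}N\rfloor\Z^2$. Their number is bounded in $N$, and each overlaps at most $C$ of the others. By Theorem~\ref{t.flat} and~\eqref{e.change}, with probability tending to one, $h$ fails to be $\eps$-flat on at most $C_\eps2^k$ of them.

Flatness passes to uniform limits. So, almost surely, $\bar h$ fails to be $\eps$-flat on at most $C_\eps2^k$ of the limiting squares, which have side $4\cdot2^{-k}$. The points that lie in such a square for infinitely many $k$ form a set of dimension at most one. Take the union of these sets over $\eps=1,1/2,1/3,\dots$ If $z\in(0,T)\times[0,1]$ is outside the union, then $\bar h$ is within $o(2^{-k})$ of an affine function on the ball of radius $2^{-k}$ about $z$. Every blow-up limit at $z$ is therefore affine.
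\end{proof}

\subsection{Microscopic and macroscopic entropy}

For an arc $I\subset\T$, let $NI$ be the set of sites $x$ with $x/N\in I$, and define
\[
	S^\ell_I(\eta)=\frac1N\sum_{x\in NI}s(\eta^\ell(x)).
\]
The first lemma is the second law for the whole circle.

\begin{Lemma}\label{l.global}
Fix $\gamma>0$. Let $\ell$ be large, and then $N$ large. If $\xi_t$ is the process~\eqref{e.L} with any initial law $\mu$, then, for each $t\geq0$,
\[
	\P\Big(S^\ell_\T(\xi_t)>\frac{\log\mu(\xi_0)+H_N(\xi_0)}N+\gamma\Big)\leq e^{-\gamma N/2}.
\]
\end{Lemma}

\begin{proof}
Since $\nu_N$ is invariant,
\[
	\E\Big[\frac{\nu_N(\xi_0)}{\mu(\xi_0)}\,e^{NS^\ell_\T(\xi_t)}\Big]\leq\int e^{NS^\ell_\T}\,d\nu_N.
\]
Up to $O(\ell)$, the quantity $NS^\ell_\T$ is the mean, over $\ell$ offsets, of the sums $\sum_B\ell s(n_B/\ell)$. Here $B$ runs over consecutive disjoint blocks of length $\ell$, and $n_B$ is the number of particles in $B$. Use Jensen's inequality in the offset and drop the interactions between blocks. Each block then contributes a factor at most $C\sum_nZ_{\ell,n}e^{\ell s(n/\ell)}$, which is $e^{o(\ell)}$ by Lemma~\ref{l.gibbs}(c). Markov's inequality finishes the proof.
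\end{proof}

The second lemma bounds the microscopic entropy by the macroscopic one. Results of this type are due to Kosygina~\cite{Kosygina}.

\begin{Lemma}\label{l.micro}
Let $I\neq\T$ be an arc, and let $\mu_{t,I}$ be the law of $\eta_{Nt}$ restricted to $NI$. Then
\[
	\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^T\E\Big(\frac{\log\mu_{t,I}(\eta_{Nt})+H_{NI}(\eta_{Nt})}N-S^\ell_I(\eta_{Nt})\Big)^+dt=0.
\]
\end{Lemma}

\begin{proof}
Let $R_0$ exceed the range of $U$. Place blocks $B$ of length $\ell$ in $NI$ with period $\ell+R_0$, keeping distance at least $R_0$ from the ends. Condition $\nu_N$ on the particle numbers $n_B$ and on all sites outside the blocks. The result is a product of canonical measures.

Let $\mu$ be the law of $\eta_{Nt}$. Let $\tilde\mu$ give the conditioning variables the same law as $\mu$ does, and have these products as its conditional laws. Each canonical measure satisfies a logarithmic Sobolev inequality with a constant $C_\ell$, because exchanges connect its finite support. This inequality tensorizes. Since passing to marginals decreases relative entropy,
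\[
	\int\Big(\log\frac{\mu_{t,I}}{\tilde\mu_I}\Big)^+d\mu_{t,I}
	\leq1+\Ent(\mu|\tilde\mu)
	\leq1+C_\ell\sum_xD_x(\sqrt{f_{Nt}}),
\]
where $\tilde\mu_I$ is the marginal of $\tilde\mu$ on $NI$. By~\eqref{e.production}, the integral of the right side over $t\in(0,T)$ is bounded in $N$.

On the other hand, $\tilde\mu_I\leq\prod_BCe^{-H_B}/Z_{\ell,n_B}$. By Lemma~\ref{l.gibbs}(c),
\[
	\log\tilde\mu_I+H_{NI}\leq\sum_B\ell s(n_B/\ell)+\eps_\ell N+O(\ell),
\]
where $\eps_\ell\to0$. The lemma follows by averaging over the $\ell+R_0$ positions of the blocks.
\end{proof}

\subsection{Localizing the second law}

Write $s(u|k)=s(u)-s(k)-s'(k)(u-k)\geq0$. For $\tau>0$, let
\[
	\Phi(t,x)=\bar h(t,x)-\bar h(t+\tau,x)
\]
be the mass that crosses $x$ during $(t,t+\tau)$. For $k\in(0,1)$, define
\[
\begin{split}
	\Theta^+_\tau(t,x;k)&=q(k)+s'(k)\Big(\frac{\Phi(t,x)}\tau-j(k)\Big)+\frac1\tau\int_{x-W\tau}^xs(\rho(t,y)|k)\,dy,\\
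	\Theta^-_\tau(t,x;k)&=q(k)+s'(k)\Big(\frac{\Phi(t,x)}\tau-j(k)\Big)-\frac1\tau\int_x^{x+W\tau}s(\rho(t,y)|k)\,dy.
\end{split}
\]

\begin{Proposition}\label{p.surgery}
Fix $a<b$, densities $k,k'\in(0,1)$, an integer $n\geq1$, and $\tau>0$ with $(2n+4)W\tau\leq1-(b-a)$. Almost surely, for almost every $t\in(0,T-\tau)$,
\[
	\frac1\tau\int_a^b\big(s(\rho(t+\tau,x))-s(\rho(t,x))\big)\,dx
	\leq\Theta^+_\tau(t,a;k)-\Theta^-_\tau(t,b;k')+\frac{C_{k,k'}}n.
\]
\end{Proposition}

\begin{proof}
In this proof, $o(1)$ denotes a term that tends to zero in measure, with respect to $dt\otimes\P$, as $N\to\infty$ and then $\ell\to\infty$.

\step{Step one: the auxiliary process.}
Let $w=W\tau$ and $I=(a-w,b+w]$. Divide the rest of the circle into equal arcs $P_i=(z_i,z_{i+1}]$, for $0\leq i\leq n$, with $z_0=b+w$ and $z_{n+1}=a+1-w$. Each has length at least $2w$. Put $k_i=k'+i(k-k')/n$.

Let $\xi_0$ equal $\eta_{Nt}$ on $NI$, and sample it independently from $\nu^{k_i}$ on each $NP_i$. Run $\xi$ with the clocks that $\eta$ uses after time $Nt$. The macroscopic profile of $\xi_0$ is the function $\tilde\rho$ equal to $\rho(t,\cdot)$ on $I$ and to $k_i$ on $P_i$.

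The law $\mu$ of $\xi_0$ is a product over these $n+2$ arcs. Apply Lemma~\ref{l.micro} and~\eqref{e.strong} on $I$, and apply Lemma~\ref{l.gibbs}(b) and the law of large numbers on each $P_i$. This gives
\[
	N^{-1}\big(\log\mu(\xi_0)+H_N(\xi_0)\big)\leq\int_\T s(\tilde\rho)\,dx+o(1).
\]
By Lemma~\ref{l.global},
\begin{equation}\label{e.upper}
	S^\ell_\T(\xi_{N\tau})\leq\int_\T s(\tilde\rho)\,dx+o(1).
\end{equation}

\step{Step two: a lower bound on the final entropy.}
By finite speed of propagation, $\xi$ agrees with $\eta_{Nt+\cdot}$ on a macroscopic neighborhood of $[a,b]$ up to time $N\tau$, with probability tending to one. So, by~\eqref{e.strong},
\begin{equation}\label{e.inside}
	S^\ell_{(a,b]}(\xi_{N\tau})=\int_a^bs(\rho(t+\tau,x))\,dx+o(1).
\end{equation}

Let $y_0=b$, $y_{n+1}=a+1$, and $y_i=z_i+w$ for $1\leq i\leq n$. The net number of $\xi$-particles that cross $Ny_i$ by time $N\tau$ is $N(\Phi_i+o(1))$, where
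\[
	\Phi_0=\Phi(t,b),\qquad\Phi_{n+1}=\Phi(t,a),\qquad\Phi_i=\tau j(k_i)\quad\text{for }1\leq i\leq n.
\]
The last formula follows from~\eqref{e.lln} and finite speed of propagation, since $y_i$ is at distance at least $w$ from both ends of $P_i$.

On $O_i=(y_i,y_{i+1}]$, bound $s$ from below by its tangent line at $k_i$. Conservation of particles then gives
\begin{equation}\label{e.outside}
	S^\ell_{O_i}(\xi_{N\tau})\geq\int_{O_i}\big(s(\tilde\rho)-s(\tilde\rho|k_i)\big)\,dx+s'(k_i)(\Phi_i-\Phi_{i+1})-o(1).
\end{equation}

\step{Step three: summing along the staircase.}
Insert~\eqref{e.inside} and~\eqref{e.outside} in~\eqref{e.upper}. Apart from $o(1)$, no term depends on $N$ or $\ell$. Thus, $dt\otimes\P$-almost everywhere,
\[
	\int_a^b\big(s(\rho(t+\tau,x))-s(\rho(t,x))\big)\,dx
	\leq\sum_{i=0}^n\int_{O_i}s(\tilde\rho|k_i)\,dx+\sum_{i=0}^ns'(k_i)(\Phi_{i+1}-\Phi_i).
\]
The first sum equals
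\[
	\int_b^{b+w}s(\rho(t,y)|k')\,dy+\int_{a-w}^as(\rho(t,y)|k)\,dy+w\sum_{i=0}^{n-1}s(k_{i+1}|k_i),
\]
and its last term is $O_{k,k'}(\tau/n)$. The second sum equals
\[
	s'(k)\big(\Phi(t,a)-\tau j(k)\big)-s'(k')\big(\Phi(t,b)-\tau j(k')\big)+\tau\sum_{i=0}^{n-1}s'(k_i)\big(j(k_{i+1})-j(k_i)\big),
\]
and its last term is $\tau(q(k)-q(k'))+O_{k,k'}(\tau/n)$. Dividing by $\tau$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.limit}(ii)]
By Fubini's theorem, almost surely, Proposition~\ref{p.surgery} holds for all $n$, all rational $\tau,k,k'$, and almost every admissible $(t,a,b)$. Fix such a realization.

Let $0\leq\vartheta\in C_c^\infty((0,T))$. Let $\beta_1,\beta_2$ be smooth probability densities supported in a common interval of length $1/2$, with the support of $\beta_1$ to the left of that of $\beta_2$. Let $\varphi\geq0$ be the compactly supported primitive of $\beta_1-\beta_2$.

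Fix a finite set $\mathcal K$ of rationals in $(0,1)$. In Proposition~\ref{p.surgery}, choose the best $k,k'\in\mathcal K$ for each $(t,a,b)$, and integrate against $\vartheta(t)\beta_1(a)\beta_2(b)$. As $\tau\to0$, the functions $\Theta^\pm_\tau(\cdot,\cdot;k)$ converge in $L^1_{\rm loc}$ to $\Theta^\pm(\rho;k)$, where
\[
	\Theta^\pm(u;k)=q(k)+s'(k)(j(u)-j(k))\pm Ws(u|k).
\]
Letting $\tau\to0$ and then $n\to\infty$, we obtain
\[
	-\iint\vartheta'\varphi\,s(\rho)\,dx\,dt
	\leq\iint\vartheta\Big(\beta_1\min_{k\in\mathcal K}\Theta^+(\rho;k)-\beta_2\max_{k\in\mathcal K}\Theta^-(\rho;k)\Big)\,dx\,dt.
\]
By Lemma~\ref{l.gibbs}(a), $\Theta^\pm(u;k)\to q(u)$ as $k\to u$, including when $u\in\{0,1\}$. Let $\mathcal K$ increase to all rationals in $(0,1)$. Monotone convergence gives
\[
	\iint\big(s(\rho)\,\partial_t(\vartheta\varphi)+q(\rho)\,\partial_x(\vartheta\varphi)\big)\,dx\,dt\geq0.
\]
The products $\vartheta\varphi$ include all translates of a sequence of mollifiers. Hence the distribution $\partial_ts(\rho)+\partial_xq(\rho)$ is nonpositive.
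\end{proof}

\section{Remaining technical lemmas}\label{s.technical}

\subsection{Martingales near the graph of the flux}

\begin{proof}[Proof of Lemma~\ref{l.martingale}]
We may assume $\delta\leq1$. Let $a_k=u_{k+1}-u_k$, so that $\sum_k\E a_k^2\leq1$. Let $d_k=v_k-j(u_k)$ and $B_k=j''(u_k)$. Write $\E_k$ for the conditional expectation at time $k$. Taylor's formula gives
\begin{equation}\label{e.drift}
	\E_k(d_{k+1}-d_k)=\big(-\tfrac12B_k+O(\delta)\big)\E_ka_k^2
	\quad\text{and}\quad
	|\E_k(B_{k+1}-B_k)|\lesssim\E_ka_k^2.
\end{equation}
Since $|d_k|\leq\delta$, it follows that
\[
	\sum_k\E(d_{k+1}-d_k)^2=\E(d_n^2-d_0^2)-2\sum_k\E\,d_k(d_{k+1}-d_k)\lesssim\delta.
\]
Now take expectations in
\[
	B_{k+1}d_{k+1}-B_kd_k=B_k(d_{k+1}-d_k)+d_k(B_{k+1}-B_k)+(B_{k+1}-B_k)(d_{k+1}-d_k)
\]
and sum over $k$. The left side contributes $O(\delta)$, and so does the middle term on the right. The last term contributes $O(\sqrt\delta)$ by the Cauchy--Schwarz inequality. By~\eqref{e.drift}, we conclude that $\sum_k\E B_k^2a_k^2\lesssim\sqrt\delta$.

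Let $\Psi''=(j'')^2$. Another Taylor expansion gives
\[
	\E\big[\Psi(u_n)-\Psi(u_0)-\Psi'(u_0)(u_n-u_0)\big]=\frac12\sum_k\E B_k^2a_k^2+O(\delta)\lesssim\sqrt\delta.
\]
The function $\Psi$ is strictly convex because $j''$ has finitely many zeros. By compactness, for each $\gamma>0$ the bracket is bounded below by a positive constant when $|u_n-u_0|\geq\gamma$. The lemma follows.
\end{proof}

\subsection{One-dimensional Gibbs measures}

\begin{proof}[Proof of Lemma~\ref{l.gibbs}]
After a translation, $U$ and $g$ depend on the sites $0,\dots,R_0$. Consider the transfer matrix on words of length $R_0$ that appends a letter $\zeta(R_0)$ with weight $z^{\zeta(R_0)}e^{-U+\theta g}$. For $z>0$ it is primitive. For $z=0$ it has exactly one nonzero eigenvalue, which is simple and positive. So the logarithm $P(z,\theta)$ of its leading eigenvalue is analytic near $[0,\infty)\times\{0\}$.

We have $p(\lambda)=P(e^\lambda,0)$, $\rho=z\partial_zP$, and $\hat g=\partial_\theta P$. Moreover $p''>0$, since $\eta(0)$ is not cohomologous to a constant. Also $\partial_zP(0,0)>0$, since it is the weight of an isolated particle. Thus $z$ is an analytic function of $\rho\in[0,1)$ with a simple zero at $0$. Exchanging particles and holes treats $\rho=1$. This proves (a), and (b) is the Perron--Frobenius formula for $\nu^\rho$.

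For (c) and (d), compactness lets us restrict to sequences with $n/\ell\to\rho$. If $\rho\in\{0,1\}$, the configuration is constant on all but $o(\ell)$ sites, and both claims are immediate.

Otherwise, let $\lambda=s'(\rho)$ and let $\pi_\ell\propto e^{\lambda|\zeta|-H_B}$. Since $P$ is differentiable, Chernoff's bound shows that the block average of any local function concentrates exponentially, under $\pi_\ell$, at its $\nu^\rho$-mean. In particular, some $n'=n+o(\ell)$ has $\pi_\ell(|\zeta|=n')\geq1/(2\ell+2)$. Adding a particle changes $H_B$ by $O(1)$, so $Z_{\ell,m+1}/Z_{\ell,m}$ is comparable to $(\ell-m)/(m+1)$. Hence $\pi_\ell(|\zeta|=n)=e^{-o(\ell)}$, which is (c). Conditioning on an event of this probability preserves exponential concentration, and boundary conditions change all weights by bounded factors. This gives (d).
\end{proof}

\subsection{A subexponential Poincar\'e inequality}

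We use canonical paths and complementary configurations~\cite{JerrumSinclair}. The sites are ordered so as to stay balanced, in the spirit of~\cite{MorrisSinclair}.

\begin{proof}[Proof of Lemma~\ref{l.poincare}]
Let $\sigma,\sigma'$ be in the support of $\pi$, and let $E$ be the set where they differ. Call a subset of $E$ balanced if $\sigma-\sigma'$ sums to zero on it. The set $E$ itself is balanced.

Arrange a balanced set of $2k\geq4$ sites in cyclic order, and consider its arcs of $2\lfloor k/2\rfloor$ sites. Their sums are even, have mean zero, and change by at most two from one arc to the next. So some arc is balanced, and so is its complement. Repeating this splits $E$ into balanced pairs through a binary tree of depth $O(\log\ell)$. List the pairs in depth-first order. Each initial segment of the list has union $E\cap A$, where $A$ is a union of $O(\log\ell)$ intervals, because it is determined by the splittings along one branch.

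Go from $\sigma$ to $\sigma'$ by exchanging the pairs in this order. To exchange $y<y'$, carry the value at $y$ to $y'$ by nearest neighbor moves, and then carry the other value back. The whole path has at most $\ell^2$ steps.

Let $\zeta$ be a configuration on the path, and let $\omega$ be the configuration at the start of the current pair. Then $\omega$ equals $\sigma'$ on a set $A$ as above and $\sigma$ elsewhere. Let $\omega'$ equal $\sigma$ on $A$ and $\sigma'$ elsewhere; it has the same number of particles. The configuration $\zeta$ is obtained from $\omega$ by $O(1)$ cuts and shifts, so their energies differ by $O(1)$. Since $A$ has $O(\log\ell)$ endpoints,
\[
	\pi(\sigma)\pi(\sigma')\leq\ell^C\pi(\zeta)\pi(\omega').
\]

The pair $(\sigma,\sigma')$ can be recovered from $\zeta$ and $\omega'$ together with $A$, $y$, $y'$, and the number of moves made for the current pair. The last four have at most $e^{C(\log\ell)^2}$ possible values. Summing over $\omega'$, the paths through $\zeta$ have total $\pi\otimes\pi$ weight at most $e^{C(\log\ell)^2}\pi(\zeta)$. The lemma follows by applying the Cauchy--Schwarz inequality along each path in
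\[
	\operatorname{Var}_\pi(F)=\frac12\sum_{\sigma,\sigma'}\pi(\sigma)\pi(\sigma')\big(F(\sigma)-F(\sigma')\big)^2.\qedhere
\]
\end{proof}

\end{document}
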